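\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{indentfirst}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\dd}{\,\mathrm d}

\title{The Quasi-Riemann Hypothesis for elliptic curves\\
from a density hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the density hypothesis for elliptic curves over $\Q$, ordered
by height, implies that the $L$-function of every such curve with
$j\ne0,1728$ has no zeros in $\Re s>99/100$, the critical line being
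$\Re s=1/2$. Unconditionally, a single zero in this half-plane forces a
positive power of the number of curves to violate the Riemann Hypothesis.
The main ingredient is an unconditional bound for M\"obius-weighted sums of
Frobenius traces, averaged over the family, whose length exceeds the $3/2$
power of the discriminant. It follows from the self-duality of the phase
$h^3/(ck^2)$ and three Poisson summations against a Jacobi symbol. The
nonminimal Weierstrass models of a fixed curve supply the main term.
\end{abstract}

\section{Introduction}

Our purpose is to carry the recent work on the Quasi-Riemann Hypothesis over
to elliptic curves without complex multiplication.

OpenAI proved that Dirichlet $L$-functions have no zeros in $\Re s>7/8$
\cite{qrh}. Ji obtained a zero-free half-plane for $\zeta_{\Q(i)}$ by a
shorter argument with quartic Gauss sums \cite{ji}, and such half-planes are
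now known for Hecke characters of finite order over every number field; see
\cite{liu}. Alp\"oge has announced a proof of the Riemann Hypothesis for
Dirichlet $L$-functions \cite{alpoge}, which we do not use. No zero-free
half-plane $\Re s>1-\delta$ is known for any elliptic curve without complex
multiplication. Sono \cite{sono} identifies two obstacles to the method of
\cite{qrh} in degree two: an estimate for the dual sum, and a zero-density
estimate. For elliptic curves we overcome the first, by replacing the family
of twists with the family of all Weierstrass equations.

For integers $a,b$ with $\Delta=4a^3+27b^2\ne0$, let $E_{a,b}$ be the curve
$y^2=x^3+ax+b$, and normalize $L(s,E_{a,b})$ to have critical line
$\Re s=1/2$. The \emph{height} of $(a,b)$ is $\max(|a|^{1/4},|b|^{1/6})$.
The pair is \emph{minimal} if no prime $p$ has $p^4\mid a$ and $p^6\mid b$.
Let $\mathcal E$ be the set of curves given by minimal pairs with $ab\ne0$.
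These are the elliptic curves over $\Q$ with $j\ne0,1728$, and
$\asymp Q^{10}$ of them have height at most $Q$. Let $N(\sigma,Q,T)$ count
the curves in $\mathcal E$ of height at most $Q$ whose $L$-function has a
zero with $\Re s\ge\sigma$ and $|\Im s|\le T$.

\begin{theorem}\label{thm:main}
Suppose that there are $\eta,C>0$ such that, for all $1/2<\sigma<1$,
$\eps>0$ and $Q,T\ge1$,
\begin{equation}\label{eq:density}
N(\sigma,Q,T)\ll_{\sigma,\eps}T^C\bigl(Q^{20(1-\sigma)+\eps}+Q^{1-\eta}\bigr).
\end{equation}
Then for every $E\in\mathcal E$, the function $L(s,E)$ has no zeros in
$\Re s>99/100$.
\end{theorem}

Without the term $Q^{1-\eta}$, \eqref{eq:density} is the usual density
hypothesis for a family of size $Q^{10}$. It is open, so the theorem falls
short of an unconditional half-plane. Its content is that a statement about
most curves, which on its face restricts no individual curve, implies a
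statement about all of them. By the explicit formula, the conclusion gives
$\sum_{p\le x}a_p(E)\ll_{E,\eps}x^{149/100+\eps}$ for the traces of Frobenius.
The contrapositive of the theorem gives the following unconditional dichotomy.

\begin{corollary}\label{cor:dichotomy}
Either no curve in $\mathcal E$ has an $L$-function with a zero in
$\Re s>99/100$, or for every $\eta>0$ there are arbitrarily large $Q$ such
that the Riemann Hypothesis fails for more than $Q^{1-\eta}$ curves in
$\mathcal E$ of height at most $Q$.
\end{corollary}

Other hypotheses are known to give zero-free half-planes in degree two. They
concern exponential sums over primes \cite{ils} or long mollifiers
\cite{dwz}. The plan of our proof comes from \cite{qrh,ji}: we bound a
smoothed sum by Poisson summation, extract a main term from repeated members
of the family, and control the other members by zero density. Three
ingredients make this possible for elliptic curves.

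1. We have $-a_p(E_{a,b})=\sum_{x\bmod p}\leg{x^3+ax+b}p$, so the
coefficients of $1/L(s,E_{a,b})$ are complete character sums, with no M\"obius
factor. Their Fourier transform in $(a,b)$ is essentially
$\leg kc e(h^3\bar k^2/c)$. Young used this formula at prime moduli, and also
studied the resulting sum with the primes replaced by integers \cite{young}.
That is the closest earlier work to our Proposition~\ref{prop:dual}.

2. The phase $h^3/c$ is its own Legendre transform, up to constants; see
\cite{ekp}. Our modulus $k^2$ is a square, so stationary phase is exact and
Poisson summation in $(c,h)$ reproduces the phase. It also moves the Jacobi
symbol to a different pair of variables.

3. We can then apply Poisson summation three more times, and each step
shortens the sum. These steps are an elementary form of the functional
equations of the quadratic double Dirichlet series \cite{gh}. They require
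the Jacobi symbol to be completed to the coefficient of Zagier's $L$-series
\cite{zagier}. We show that the completion changes $1/L(s,E_{a,b})$ only by
a convergent Euler product.

\section{Notation and main propositions}

\subsection{Arithmetic notation}

Write $e(x)=\exp(2\pi ix)$. For odd $k$, put $\epsilon_k=1$ or $i$ according
as $k\equiv1$ or $3\pmod4$. The letter $\eps$ denotes an arbitrarily small
positive number, which may change from line to line. Implied constants may
depend on $\eps$, on the constants in \eqref{eq:density}, and on the curve and
weights fixed below. For an integer $m$ and an odd $k>0$, put
\[
J(m,k)=\sum_{d^2\mid\gcd(m,k)}d\leg{m/d^2}{k/d^2}.
\]
This is multiplicative in $k$ and periodic in $m$ modulo $k$. Only the term
with $d^2=\gcd(m,k)$ can be nonzero. Hence $|J(m,k)|\le\gcd(m,k)^{1/2}$, and
$J(0,k)$ is $\sqrt k$ if $k$ is a square and $0$ otherwise.

For a place $p\le\infty$ of $\Q$, let $(c,k)_p$ be the Hilbert symbol. Let
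$\psi=\psi_p$ be the standard additive character, with $\psi_\infty=e$ and
$\prod_p\psi_p=1$ on $\Q$. Measures are self-dual. In calculations at a prime
$p\ge5$, we write $v$ for the valuation, $|\cdot|$ for the absolute value on
$\Q_p$, $U=\Z_p^\times$, $\kappa=v(k)$, and $\chi(x)$ for the Legendre symbol
of the unit part of $x$.

For a function $F(c,h,k)$ on $\Q_p^2\times\Q_p^\times$ and $c,\ell\ne0$,
define
\begin{align*}
\mathcal AF(c;a,b)&=|c|^{-1}\iint(c,k)_p\,F(c,h,k)\,
\psi\Bigl(\frac{h^3/k^2+ah+bk}c\Bigr)\dd h\dd k,\\
\mathcal BF(\ell;m,k)&=|k|^{-2}\iint F(c,h,k)\,
\psi\Bigl(\frac{3hm-c\ell-m^3/\ell}{k^2}\Bigr)\dd c\dd h.
\end{align*}
For $p\ge5$, let $J_0=\one_{\Z_p}$ and $J_i=\chi^i\one_U$ for $i\ge1$, and put
\[
\rho(y)=\int_U\psi(y\ell)\dd\ell,\qquad
\theta_i(y)=\int J_i(m)\psi(-3ym)\dd m.
\]
The functions $\rho$ and $\theta_i$ are supported on $p^{-1}\Z_p$ and periodic
modulo $\Z_p$. Moreover $\theta_0=\one_{\Z_p}$,
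$|\theta_i(y)|\le\min(1,|y|^{-1/2})$, and
$\theta_i(uy)=\chi(u)^i\theta_i(y)$ for $u\in U$. Define
$F_p=\sum_{j\ge0}F^j$, where $F^j=0$ for $\kappa<2j$,
\[
F^0=\begin{cases}
\one_{c,h\in\Z_p},&\kappa=0,\\
\one_{c\in U,\,h\in\Z_p}\,\chi(c)^\kappa\psi(-h^3/ck^2),&\kappa\ge1,
\end{cases}
\]
and for $j\ge1$,
\[
F^j=\begin{cases}
p^{2\kappa-j}\rho(c/p^{2\kappa})\,\theta_{\kappa-2j}(h/p^{2\kappa-2j}),
&2j\le\kappa\le3j,\\
p^{5j}\one_{v(c)=6j,\,v(h)=4j}\,\chi(c)^\kappa\psi(-h^3/ck^2),&\kappa>3j.
\end{cases}
\]
The terms with $j\ge1$ will complete the Jacobi symbol to $J$. Let
$\alpha_{a,b}$ be the multiplicative function on positive integers coprime to
$6$ with
\[
\alpha_{a,b}(p^n)=\epsilon_{p^n}\,\mathcal AF_p(p^n;a,b).
\]
Lemma~\ref{lem:coeff} will show that
$\alpha_{a,b}(p)=-a_p(E_{a,b})/\sqrt p$ for $p\nmid\Delta$.

\subsection{Decomposition of the smoothed sum}

Fix $E=E_{a_0,b_0}\in\mathcal E$. Let $M$ be the product of all primes up to
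a sufficiently large constant, which exceeds every prime factor of
$6a_0b_0\Delta(a_0,b_0)$. Fix an integer $b_0'\ne0,\pm b_0$ with
$\Delta(a_0,b_0')\ne0$. For $p\mid M$, put
$\omega_p=\one_{\mathcal U}-\one_{\mathcal U'}$, where
$\mathcal U,\mathcal U'\subset\Z_p^2$ are balls of the same radius about
$(a_0,b_0)$ and $(a_0,b_0')$. Take the radius so small that $ab\Delta\ne0$ on
both balls, and that any point $(a_0d^2,b_0d^3)$ of their union lies in
$\mathcal U$ and has $d\in1+p\Z_p$. Write $\omega=\prod_{p\mid M}\omega_p$.

Let $Y$ be large, and let $\operatorname{avg}_q$ denote the average over
primes $q\equiv3\pmod4$ with $Y\le q<2Y$. Put $\omega_q(a,b)=\leg dq$ if
$(a,b)\equiv(a_0d^2,b_0d^3)\pmod q$ for some $d$, and $\omega_q(a,b)=0$
otherwise. This function is odd in $b$. Thus for every $p\mid Mq$, the
function $\omega_p$ has mean zero in $b$ for each fixed $a$.

Let $W_0(y)=\exp(-\log^2y)\sin(2\pi\log y)$ for $y>0$, and $W_0(y)=0$ for
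$y\le0$. This is Stieltjes' example of a Schwartz function with vanishing
moments, since
\begin{equation}\label{eq:stieltjes}
\int_0^\infty W_0(y)y^{s-1}\dd y=\sqrt\pi\,\exp(s^2/4-\pi^2)\sin\pi s.
\end{equation}
Fix any $V\in C_c^\infty(\R\times(1/2,2))$, and put
\[
W(y,a,b)=\frac{W_0(y)}y\iint V(h,k)\,
e\Bigl(\frac{h^3/k^2+ah+bk}y\Bigr)\dd h\dd k.
\]
By integration by parts, $W$ and its derivatives decay faster than any power
of $y+y^{-1}+|a|+|b|$. We study the sum
\begin{equation}\label{eq:I}
\begin{gathered}
I(X,t)=\operatorname{avg}_q\sum_{a,b\in\Z}\omega(a,b)\,\omega_q(a,b)\,
\mathcal T_q(a,b),\\
\mathcal T_q(a,b)=\sum_{\substack{c\ge1\\ \gcd(c,Mq)=1}}\alpha_{a,b}(c)\,
W\Bigl(\frac cX,\frac a{t^4},\frac b{t^6}\Bigr).
\end{gathered}
\end{equation}
Write $I=I_{\rm pr}+I_{\rm np}$. The \emph{principal} part $I_{\rm pr}$ comes
from the pairs $(a_0u^4,b_0u^6)$ with $u$ a positive integer, which are the
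models of $E$. The \emph{nonprincipal} part comes from all other pairs.

\subsection{Mellin transform of the main term}

Put
\[
\widetilde W(s,a,b)=\int_0^\infty W(y,a,b)y^{s-1}\dd y,\qquad
\mathcal W(s)=\int_0^\infty\widetilde W(s,a_0u^4,b_0u^6)\dd u.
\]
Both are entire in $s$ and decay rapidly in vertical strips. Let $L_p(s,E)$ be
the Euler factor of $L(s,E)$, and let $\varpi>0$ be the mean of the periodic
function $u\mapsto\omega(a_0u^4,b_0u^6)$. Define
\begin{equation}\label{eq:Q}
\begin{gathered}
D_p(s;a,b)=\sum_{n\ge0}\frac{\alpha_{a,b}(p^n)}{p^{ns}},\qquad
P_{p,j}(s)=L_p(s,E)D_p(s;a_0p^{4j},b_0p^{6j}),\\
\mathcal Q(s)=\varpi\prod_{p\mid M}L_p(s,E)
\prod_{p\nmid M}\Bigl((1-p^{-1})\sum_{j\ge0}p^{-j}P_{p,j}(s)\Bigr).
\end{gathered}
\end{equation}
By Lemma~\ref{lem:nonzero}, $\mathcal Q$ is holomorphic, bounded and nonzero
in $\Re s>19/20$. The main term involves
\[
S(X)=\frac1{2\pi i}\int_{(2)}\frac{\mathcal W(s)\mathcal Q(s)}{L(s,E)}X^s\dd s.
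\]

\subsection{Three propositions}

The following combination removes two secondary terms from $I$:
\begin{equation}\label{eq:Istar}
I^*(X,t)=I(X,t)-(2^{-13}+2^{-14})I(2^{12}X,2t)+2^{-27}I(2^{24}X,4t).
\end{equation}
The first proposition is unconditional.

\begin{proposition}[Upper bound for the smoothed sum]\label{prop:dual}
There is an absolute constant $C_0\ge1$ such that, for $t\ge1$,
$X\ge t^{18}$ and $Y\le X$,
\[
I^*(X,t)\ll Y^{C_0}X^{2+\eps}t^{-18}.
\]
\end{proposition}

Let $\Theta\le1$ be the supremum of the real parts of the zeros of the
$L$-functions of all curves in $\mathcal E$. In the next two propositions we
suppose that $\Theta\ge99/100$ and
\begin{equation}\label{eq:parameters}
X\asymp t^{94/5},\qquad Y\asymp t^{1/(100C_0)}.
\end{equation}

\begin{proposition}[The nonprincipal contribution]\label{prop:np}
If \eqref{eq:density} holds with $\eta\le1/2$, then
\[
I_{\rm np}(X,t)\ll tX^{99/100}+tX^{\Theta+\eps}Y^{-\eta/18}.
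\]
\end{proposition}

\begin{proposition}[The main term]\label{prop:pr}
We have $I_{\rm pr}(X,t)=tS(X)+O(tX^{\Theta+\eps}Y^{-1/2})$.
\end{proposition}

\subsection{Outline of the proof}

A zero of $L(s,E)$ with real part $\beta$ contributes about $tX^\beta$ to $I$,
because $E$ has about $t$ models in the sum. If the other $t^{10}$ curves
exhibit square-root cancellation, they contribute at most $t^{10}X^{1/2}$.
A zero near $1$ is therefore visible only when $X>t^{18}$, and in that range
we need a bound for $I^*$ smaller than $tX$.

Poisson summation in $(a,b)$ gives a sum over $(c,h,k)$. Poisson summation in
$(c,h)$ gives a sum over $(\ell,m,k)$ containing $J(m,k)$. We then fix $\ell$
and apply Poisson summation alternately in the other two variables, three
times in all. The lengths change as follows:
\[
\Bigl(X,\frac X{t^4},\frac X{t^6}\Bigr)\longrightarrow
\Bigl(\frac X{t^{12}},\frac X{t^8},\frac X{t^6}\Bigr)\longrightarrow
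\Bigl(\frac X{t^{12}},\frac X{t^{18}},\frac X{t^{16}}\Bigr).
\]
Weil's bound for the last summand gives $X^2t^{-18}$, which is smaller than
$tX$ for $X<t^{19}$. The choice \eqref{eq:parameters} lies between the two
thresholds.

\section{Proof of the upper bound for the smoothed sum}

\subsection{Local estimates}

In this subsection $p\ge5$, and the implied constants are absolute.

\begin{lemma}[The cubic phase]\label{lem:phase}
If $v(z)\le-2$ and $\xi\in\{1,\chi\}$, then
\[
\iint_{U^2}\xi(c)\,\psi\bigl(z(-h^3/c+3hm-c\ell)\bigr)\dd c\dd h
=\chi(-3)^{v(z)}|z|^{-1}\one_{\ell,m\in U}\,\xi(m)\psi(zm^3/\ell).
\]
If $v(z)=-1$, the integral vanishes unless $\ell,m\in\Z_p$, and then depends
only on $\ell,m,pz$ modulo $p$.
\end{lemma}

\begin{proof}
Translation of $c$ and $h$ by $z^{-1}\Z_p$ shows that the integral vanishes
unless $\ell,m\in\Z_p$. This gives the second assertion. The critical point
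equations are $m=h^2/c$ and $\ell=h^3/c^2$. They have a solution in units
modulo $p$ only if $\ell,m\in U$. The unique solution is then
$(c,h)=(m^3/\ell^2,m^2/\ell)$, with critical value $m^3/\ell$ and Hessian
determinant $3h^4/c^4$. The first assertion follows by $p$-adic stationary
phase. For odd $v(z)$, the factor $\chi(-3)$ is the sign of the binary
quadratic Gauss sum.
\end{proof}

\begin{lemma}[Coefficients at prime powers]\label{lem:coeff}
Let $n=v(c)$. The function $\mathcal AF_p(c;a,b)$ vanishes unless
$c,a,b\in\Z_p$, and then equals $1$ if $n=0$. For $u\in U$,
\begin{equation}\label{eq:scaling}
\mathcal AF_p(uc;a,b)=\chi(u)^n\mathcal AF_p(c;a,b),\qquad
\mathcal AF_p(c;u^4a,u^6b)=\mathcal AF_p(c;a,b).
\end{equation}
Let $a,b$ be integers with $\Delta\ne0$, and let $g_p$ be the $p$-part of
$\gcd(a^3,b^2)$. For $n\ge1$,
\begin{equation}\label{eq:coeff}
\alpha_{a,b}(p)=\frac1{\sqrt p}\sum_{x\bmod p}\leg{x^3+ax+b}p,\qquad
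\alpha_{a,b}(p^n)\ll n^2\min\bigl(p^{2n/3},p^{n/2}g_p^{1/6}\bigr).
\end{equation}
If $p\nmid\Delta$, then $\alpha_{a,b}(p^3)\ll1$, and $\alpha_{a,b}(p^n)=0$ for
$n=2$ and $n\ge4$.
\end{lemma}

\begin{proof}
The formulas \eqref{eq:scaling} follow from
$F_p(uc,uh,uk)=\chi(u)^\kappa F_p(c,h,k)$,
$(uc,uk)_p=\chi(u)^{\kappa+n}(c,k)_p$, and $F_p(c,u^4h,u^6k)=F_p(c,h,k)$.

Put $G=(c,k)_p\,\psi(h^3/ck^2)F_p$. It vanishes for $n<0$. For $n=0$ only
$F^0$ contributes, and $G=\one_{h,k\in\Z_p}$. Let $n\ge1$. There are two kinds
of terms.

If $n=6j$, the part of $F^j$ with $\kappa>3j$ contributes
$p^{5j}\one_{v(h)=4j,\,\kappa>3j}$ to $G$. Its contribution to
$\mathcal AF_p$ is at most $p^{4j-1}$ and is supported on $v(a)\ge2j-1$,
$v(b)\ge3j-1$. There $p\mid\Delta$ and $g_p\ge p^{6j-3}$, so this term
satisfies all the assertions.

The other terms have $j=\kappa=0$, or else $j\ge1$, $2j\le\kappa\le3j$ and
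$n\ge2\kappa-1$. There are $O(n^2)$ of them. On their supports
$x=h/k\in\Z_p$. Since $n>\kappa$ and $n\ge2\kappa-2j$, their contributions to
$G$ are periodic in $h$ and $k$ modulo $c$. Their transforms are therefore
supported on $a,b\in\Z_p$. Put $i=\kappa-2j$, $k=p^\kappa u$ and
$f(x)=x^3+ax+b$. Up to a constant of modulus at most $1$, such a term
contributes
\begin{equation}\label{eq:term}
p^{n-j}\int_{\Z_p}\theta_i(x/p^i)\int_U\chi(u)^{n+i}
\psi\bigl(p^\kappa uf(x)/c\bigr)\dd u\dd x.
\end{equation}
The constant is $1$ if $j=0$ and $\pm\rho(c/p^{2\kappa})$ otherwise. For
$n=1$ only $j=0$ occurs, and the Gauss sum in $u$ gives the formula for
$\alpha_{a,b}(p)$.

Put $N=n-\kappa$. The inner integral is at most $1$ if $v(f(x))\ge N$, at most
$p^{-1/2}$ if $v(f(x))=N-1$, and zero otherwise. We claim that
\begin{equation}\label{eq:sublevel}
\int_{|f(x)|\le\delta}\dd x\ll\delta^{1/3},\qquad
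\int_{|f(x)|\le\delta}|x|^{-1/2}\dd x\ll\delta^{1/2}g_p^{1/6}.
\end{equation}
The first bound holds because $x$ lies within $\delta^{1/3}$ of a root of $f$.
The roots have sum zero, so at least two of them attain the largest absolute
value, which is $\tau=g_p^{-1/6}$. If $|x|\ge\tau$, some root is at distance
at least $|3x|\ge\tau$ from $x$, so $x$ lies within $(\delta/\tau)^{1/2}$ of
another root. If $|x|<\tau$, then $x$ lies within $\delta/\tau^2$ of the
third root. The integral of $|x|^{-1/2}$ over a set is bounded by a constant
times the square root of its measure. This proves \eqref{eq:sublevel}. As
$|\theta_i(x/p^i)|\le\min(1,p^{-i/2}|x|^{-1/2})$, the expression
\eqref{eq:term} is
\[
\ll\min\bigl(p^{n-j-N/3},\,p^{n-j-i/2-N/2}g_p^{1/6}\bigr)
\le\min\bigl(p^{2n/3},p^{n/2}g_p^{1/6}\bigr).
\]

Finally let $p\nmid\Delta$. If $N\ge2$, we may restrict \eqref{eq:term} to
$p\mid f(x)$, where $f'(x)\in U$. Since $i\le N-1$, translation of $x$ by
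$p^{N-1}\Z_p$ shows that \eqref{eq:term} vanishes. The only term with $N=1$
and $n>1$ has $(j,\kappa,n)=(1,2,3)$. Its modulus is
$|\alpha_{a,b}(p)|\le2$.
\end{proof}

A \emph{piece} with exponents $(\kappa,\mu,r)$ is a function of $(m,k)$
supported on $p^\mu\Z_p\times p^\kappa U$, which there depends only on
$(m/p^\mu,k/p^\kappa)$ modulo $p^r$.

\begin{lemma}[The dual local function]\label{lem:duallocal}
Let $n=v(\ell)$. The function $\mathcal BF_p(\ell;m,k)$ vanishes unless
$\ell,m,k\in\Z_p$, and then equals $J(m,p^\kappa)$ if $n=0$. If $n\ge1$, it is
a sum of pieces, at most three for each $\kappa$. Each is invariant under
$(m,k)\mapsto(u^2m,u^3k)$ for $u\in U$, and is of one of the following kinds.
\begin{enumerate}
\item[(a)] $\kappa=\mu=0$, $r=n$, and the piece equals $\psi(-m^3/\ell k^2)$.
\item[(b)] $n=\kappa=\mu=r=1$, and the piece is a constant of modulus
$\sqrt p$.
\item[(c)] $\mu\ge2$, $\kappa\ge1+\mu/2$, $r=n-\mu\ge1$, and the piece is
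bounded by $p^{\mu+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:BFj}
\mathcal BF^j=p^j\one_{\ell\in U}J_{\kappa-2j}(m/p^{2j})
\qquad(j\ge1,\ \kappa\ge2j).
\end{equation}
For $\kappa\le3j$ this is Fourier inversion, as $\psi(m^3/\ell k^2)=1$ on the
support. For $\kappa>3j$ it is Lemma~\ref{lem:phase} with $z=p^{6j}/k^2$.

When $\kappa=0$, we have
$\mathcal BF^0=\one_{\ell,m\in\Z_p}\psi(-m^3/\ell k^2)$. When $\kappa\ge1$,
split the integral according to $i=v(h)$. The part with a given $i$ is
$p^{2\kappa-i}\psi(-m^3/\ell k^2)$ times the integral of
Lemma~\ref{lem:phase}, evaluated at $z=p^{3i}/k^2$, $\ell/p^{3i}$ and
$m/p^{2i}$.

If $3i\le2\kappa-2$, this part is
$\chi(-3)^ip^{2i}\one_{n=3i,\,v(m)=2i}\chi(m)^\kappa$. For $i=0$ it is the
right side of \eqref{eq:BFj} with $j=0$. For $i\ge1$ it is of kind (c), with
$\mu=2i$.

If $3i=2\kappa-1$, it is bounded by $p^{2i+1}$ and requires $n\ge3i$ and
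$v(m)\ge2i$. It is of kind (c), with $\mu=2i$.

The values $i\ge i_0=\lceil2\kappa/3\rceil$ together give
\[
p^\mu\one_{v(m)\ge\mu}\,\psi(-m^3/\ell k^2)
\int_U\chi(c)^\kappa\psi(-c\ell/k^2)\dd c,\qquad\mu=2\kappa-i_0,
\]
which requires $n\ge2\kappa-1$. This is of kind (b) if $\kappa=1$ and of kind
(c) if $\kappa\ge2$. In the last two cases $\mu\ge\kappa$, so
$\psi(-m^3/\ell k^2)$ has the stated period. The substitution
$(c,h)\mapsto(u^6c,u^4h)$ gives the invariance. For $n=0$, only the right
sides of \eqref{eq:BFj} with $j\ge0$ remain, and their sum is $J(m,p^\kappa)$.
\end{proof}

\subsection{Poisson summation and cubic reflection}

Fix $q$, and let $I_q$ be the corresponding sum in \eqref{eq:I}. For
$p\mid Mq$ we replace $F_p$ by
\[
\one_{c\in\Z_p^\times}\,(c,k)_p\,\psi(-h^3/ck^2)
\iint_{\Z_p^2}\omega_p(a,b)\psi\bigl(-(ah+bk)/c\bigr)\dd a\dd b,
\]
multiplied by $\epsilon_c$ if $p=2$. Then
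$\mathcal AF_p=\one_{c\in\Z_p^\times}\omega_p$, with the same extra factor at
$2$. Since $\omega_p$ has mean zero in $b$, this $F_p$ vanishes for
$k\in\Z_p$. It is thus locally constant and compactly supported on
$\Q_p^2\times\Q_p^\times$, and so is $\psi(m^3/\ell k^2)\mathcal BF_p$. Hence
there is $C_p\ge3$ such that $\mathcal BF_p$ vanishes for $v(\ell)<-C_p$, and
otherwise is a sum of pieces, one for each $\kappa$, of the following kind.
\begin{enumerate}
\item[(d)] $|\kappa|,|\mu|\le C_p$ and $r=n+C_p$, where $n=\max(v(\ell),0)$.
The piece is bounded by $p^{C_p}$, and is invariant under
$(m,k)\mapsto(u^2m,u^3k)$ for $u\equiv1\pmod{p^{C_p}}$.
\end{enumerate}
As $\omega_q$ has period $q$, we may take $C_q$ to be an absolute constant.

\begin{lemma}[Cubic reflection]\label{lem:reflection}
Put $Z=X/t^{12}$, $H=Zt^4$ and $K=Zt^6$. Then
\begin{equation}\label{eq:reflection}
I_q=\frac{t^6}Z\sum_{\ell\in\Q^\times}\sum_{m\in\Q}\sum_{k\in\Q^\times}
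\Psi_{\ell/Z}\Bigl(\frac mH,\frac kK\Bigr)\prod_{p<\infty}
\mathcal BF_p(\ell;m,k).
\end{equation}
Here $\Psi_y$ depends only on $y$ and $V$ and is supported in
$\R\times(1/2,2)$. Its Schwartz seminorms are $O_A((|y|+|y|^{-1})^{-A})$ for
every $A$.
\end{lemma}

\begin{proof}
Let $F_\infty=W_0(c/X)V(ht^4/X,kt^6/X)$, and let $\Sigma$ be the sum of
$\prod_{p\le\infty}F_p(c,h,k)$ over rational $c,h,k$ with $k\ne0$. Only
$c,k>0$ contribute. For fixed $c$, multiply the summand by
$\prod_p(c,k)_p\psi_p(h^3/ck^2)=1$. By the description of $G$ in the proof of
Lemma~\ref{lem:coeff}, the result extends to an adelic Schwartz function of
$(h,k)$, and its real factor vanishes at $k=0$. Poisson summation gives
\[
\Sigma=\sum_{c,a,b}\prod_{p\le\infty}\mathcal AF_p(c;a,b)=Xt^{-10}I_q.
\]
Here we used \eqref{eq:scaling} and quadratic reciprocity, which give
$\prod_{p\nmid Mq}\mathcal AF_p(c;a,b)=\overline{\epsilon_c}\,\alpha_{a,b}(c)$
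for positive integers $c$ coprime to $Mq$.

Alternatively, fix $k$ and apply Poisson summation in $(c,h)$, writing the
frequencies as $-\ell/k^2$ and $3m/k^2$. The terms with $\ell=0$ vanish by
\eqref{eq:stieltjes}. Inserting $\prod_p\psi_p(-m^3/\ell k^2)=1$, we get
$\Sigma=\sum_{\ell,m,k}\prod_{p\le\infty}\mathcal BF_p(\ell;m,k)$. The real
factor is $t^8\Psi_{\ell/Z}(m/H,k/K)$, where
\[
\Psi_y(m,k)=k^{-2}e\Bigl(-\frac{m^3}{yk^2}\Bigr)
\int W_0(c)\,e\Bigl(-\frac{cy}{k^2}\Bigr)\dd c
\int V(h,k)\,e\Bigl(\frac{3hm}{k^2}\Bigr)\dd h.
\]
The first integral vanishes to infinite order at $y=0$ by
\eqref{eq:stieltjes}. This gives the bound for the seminorms.
\end{proof}

\subsection{Three further Poisson summations and the upper bound}

Let $8\mid D\mid R$, and let $w$ be a function on $\Z/R\times(\Z/R)^\times$,
extended by zero when the second argument is not a unit. We say that $w$ has
\emph{weights} $(i,j)$ if there is a character $\xi$ with $\xi^2=1$ such that
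$w(u^im,u^jk)=\xi(u)w(m,k)$ for all units $u\equiv1\pmod D$. The letters
$x_0,y_0$ denote nonzero integers all of whose prime factors divide $R$. For
positive $k,x_1$ coprime to $R$, define
\begin{align*}
\mathsf Tw(x,k)&=\epsilon_k\leg Rk R^{-1/2}\sum_{m\bmod R}w(m,k)\,
e\Bigl(\frac{mx\bar k}R\Bigr),\\
\mathsf R_{x_0}w(k,x_1)&=(-1)^{(k-1)(x_1-1)/4}\leg{x_0}k w(x_0x_1,k).
\end{align*}
These are again functions modulo $R$, the second being zero when
$\gcd(k,R)>1$. Put
\[
w_1=\mathsf Tw,\qquad w_2=\mathsf T\mathsf R_{x_0}w_1,\qquad
w_3=\mathsf T\mathsf R_{y_0}w_2.
\]
The operator $\mathsf T$ changes weights $(i,j)$ to $(j-i,j)$, and
$\mathsf R_{x_0}$ exchanges them. If $w$ has weights $(2,3)$, then
$w_1,w_2,w_3$ therefore have weights $(1,3)$, $(-2,1)$, $(-3,-2)$. Taking
suprema over $x_0,y_0$ and all free arguments, put
\[
\begin{gathered}
B_1=\sup|w_1(0,\cdot)|,\qquad B_2=\sup|w_2(0,\cdot)|,\\
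B_3=\sup\frac{|w_3(0,\cdot)|}{|x_0||y_0|^{1/2}},\qquad
B_4=\sup\frac{|w_3(z,\cdot)|}{|x_0||y_0|^{3/2}\gcd(z,R)}.
\end{gathered}
\]

\begin{lemma}[Sums of the completed Jacobi symbol]\label{lem:jacobi}
Let $w$ have weights $(2,3)$, and let $\Psi$ be a Schwartz function supported
in $\R\times(1/2,2)$. Let $H,K>0$, with $R,H^{\pm1},K^{\pm1}\le X^{O(1)}$.
Then
\begin{multline*}
\sum_{m,k}J(m,k)w(m,k)\Psi\Bigl(\frac mH,\frac kK\Bigr)
=A_1H\sqrt K+A_2K\sqrt H\\
+O\Bigl(D^2X^\eps\Bigl(B_1H+B_2\frac{H\sqrt K}R+B_3K+B_4R^2\Bigr)\Bigr).
\end{multline*}
The constants $A_1,A_2$ are independent of $H,K$, and the implied constant is
bounded by a Schwartz seminorm of $\Psi$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:selfdual}
\sum_{m\bmod k}J(m,k)e(mx/k)=\epsilon_k\sqrt k\,J(x,k).
\end{equation}
It suffices to check this for $k=p^\kappa$. For odd $\kappa$, the Gauss sum
modulo $p$ takes the term $d=p^j$ of $J$ to the term $d=p^{(\kappa-1)/2-j}$.
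For even $\kappa$,
\[
J(m,p^\kappa)=\sum_{0\le j\le\kappa/2}p^j\one_{p^{2j}\mid m}
-\sum_{0\le j<\kappa/2}p^j\one_{p^{2j+1}\mid m},
\]
and the normalized transform reverses the order of the terms in each sum. By
\eqref{eq:selfdual}, Poisson summation modulo $kR$ takes the form
\begin{equation}\label{eq:poisson}
\sum_mJ(m,k)w(m,k)\phi(m)=\frac1{\sqrt{kR}}\sum_xJ(x,k)\,\mathsf Tw(x,k)\,
\widehat\phi\Bigl(\frac x{kR}\Bigr).
\end{equation}
If $x=x_0x_1$, with $x_1$ positive and coprime to $R$, reciprocity gives
$J(x,k)w_1(x,k)=J(k,x_1)\,\mathsf R_{x_0}w_1(k,x_1)$.

\emph{First summation.} Put $N=KR/H$. By \eqref{eq:poisson}, the sum equals
\[
\frac H{\sqrt{KR}}\sum_{x,k}J(x,k)w_1(x,k)\Psi_1\Bigl(\frac xN,\frac kK\Bigr),
\]
where $\Psi_1(x,k)=k^{-1/2}\int\Psi(m,k)e(-mx/k)\dd m$ is in the same class
as $\Psi$. For $x=0$ only squares $k=j^2$ contribute. We obtain $HR^{-1/2}$
times a smooth sum of $w_1(0,j^2)$ of length $\sqrt K$. This function of $j$
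is invariant under cubes of units $u\equiv1\pmod D$. It is therefore a
combination of $O(DR^\eps)$ Dirichlet characters modulo $R$, with
coefficients at most $B_1$. By the P\'olya--Vinogradov inequality, the
contribution is $A_1H\sqrt K+O(DR^\eps B_1H)$.

\emph{Second summation.} For $x=x_0x_1\ne0$, apply reciprocity and then
\eqref{eq:poisson} in $k$. With $\Psi_2$ the Fourier transform of $\Psi_1$ in
the second variable, we get
\begin{equation}\label{eq:second}
\frac{H\sqrt K}R\sum_{x_0,x_1,y}\frac{J(y,x_1)w_2(y,x_1)}{\sqrt{x_1}}\,
\Psi_2\Bigl(\frac{x_0x_1}N,\frac{yK}{x_1R}\Bigr).
\end{equation}
For $y=0$ only $x_1=j^2$ contributes. On the units modulo $R$, the function
$w_2(0,j^2)$ depends only on $j$ modulo $D$. The sum over $j$ is thus its mean
value times $(N/|x_0|)^{1/2}\int_0^\infty\Psi_2(\pm j^2,0)\dd j$, with an
error $O(D^2R^\eps B_2\min(1,N/|x_0|)^{1/2})$. Since
$\sum_{x_0}|x_0|^{-\eps}\ll R^\eps$, the contribution is
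$A_2K\sqrt H+O(D^2X^\eps B_2H\sqrt K/R)$.

\emph{Third summation.} For $y=y_0y_1\ne0$, split the sum over $x_1$ smoothly
into dyadic ranges $x_1\asymp N_1$. Apply reciprocity and \eqref{eq:poisson}
in $x_1$. Each such sum in \eqref{eq:second} is
\[
\ll\Bigl(\frac{N_1}{y_1R}\Bigr)^{1/2}\sum_z|J(z,y_1)w_3(z,y_1)|
\Bigl(1+\frac{|x_0|N_1}N+\frac{|y|K}{N_1R}+\frac{|z|N_1}{y_1R}\Bigr)^{-A}
\]
for every $A$. For $z=0$, the integer $y_1$ is a square, and summing over
$y_1$ and $N_1$ gives
\[
\ll\frac N{\sqrt K}\,\frac{\sup|w_3(0,\cdot)|}{|x_0||y_0|^{1/2}}
\le\frac{NB_3}{\sqrt K}.
\]
For $z\ne0$, the sum of $\gcd(z,y_1R)$ against the weight is
$O((y_1R)^{1+\eps}/N_1)$. The sum over $y_1$ has effective length
$N_1R/(K|y_0|)$, and the sum over $N_1$ is cut off at $N/|x_0|$. These sums
give $O(X^\eps NR^2K^{-3/2}B_4)$. The weight also cuts off $x_0$ and $y_0$ at
a fixed power of $X$, so their sums contribute $O(X^\eps)$. Multiplying by
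$H\sqrt K/R$ gives the last two error terms.
\end{proof}

To apply the lemma to \eqref{eq:reflection}, fix $\ell$ and choose one piece
at each prime dividing $Mq$ or the numerator of $\ell$. Taking products over
these primes, put
\[
m_0=\prod p^\mu,\qquad k_0=\prod p^\kappa,\qquad R=\prod p^r,
\qquad D=\prod_{p\mid Mq}p^{C_p}.
\]
Replace $(m,k)$ by $(m_0m,k_0k)$. The new variables are integers, and $k$ is
coprime to $R$. By Lemma~\ref{lem:duallocal}, the remaining primes contribute
$\leg{m_0}kJ(m,k)$. We therefore obtain a sum as in Lemma~\ref{lem:jacobi},
with lengths $H/m_0$ and $K/k_0$. The function $w$ is $\leg{m_0}k$ times the
product of the pieces, and it has weights $(2,3)$.

By the Chinese remainder theorem and reciprocity, $w,w_1,w_2,w_3$ factor over
the primes dividing $R$. At an odd prime $p$, the symbols $\leg{m_0}k$,
$\leg Rk$ and $\leg{x_0}k$ contribute $\leg kp$ to the powers $\mu$, $r$ and
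$v(x_0)$. Hence $B_i\le\prod_pB_{i,p}$, where $B_{i,p}$ is defined with the
local factors and the $p$-parts of $x_0,y_0,R$. Put
\[
\beta_1=B_{1,p}p^{-\mu},\quad\beta_2=B_{2,p}p^{-\mu-\kappa/2-r},\quad
\beta_3=B_{3,p}p^{-\kappa},\quad\beta_4=B_{4,p}p^{2r-2n}.
\]

\begin{lemma}[Sizes of the local transforms]\label{lem:sizes}
For pieces of kinds (a), (b) and (c),
\[
\beta_1,\beta_3,\beta_4\ll\begin{cases}1,&n=1,\\p^{n/2},&n\ge2,\end{cases}
\qquad
\beta_2\ll\begin{cases}p^{-1},&n\le2,\\1,&n\ge3.\end{cases}
\]
For kind (d), we have $\beta_1,\beta_3,\beta_4\ll p^{n/2+O(C_p)}$ and
$\beta_2\ll p^{O(C_p)}$.
\end{lemma}

\begin{proof}
In this proof $w,w_i$ denote the local factors. Put $\nu=v(x_0)$ and
$\nu'=v(y_0)$, and suppose that $|w|\le B$. Trivially $B_{1,p}\le Bp^{r/2}$
and $B_{2,p}\le Bp^r$. The operator $\mathsf T$ preserves the sum of squares,
and $\mathsf R_{x_0}$ multiplies it by at most $p^\nu$. Thus
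$\sum|w_3|^2\le B^2p^{2r+\nu+\nu'}$. As $w_3$ has weights $(-3,-2)$, each
value of $|w_3|$ is taken $\gg p^r$ times, or $\gg p^{r-C_p}$ times in
kind (d). It follows that
\[
B_{3,p},\,B_{4,p}\ll Bp^{r/2},
\]
with an extra factor $p^{C_p/2}$ in kind (d). These bounds settle kind (d).
In kind (c) we have $n\ge3$, and they bound $\beta_1,\ldots,\beta_4$ by powers
of $p$ with exponents
\[
\frac n2+1-\frac\mu2,\qquad1-\frac\kappa2,\qquad
\frac n2+1+\frac\mu2-\kappa,\qquad\frac n2+1-\frac{3\mu}2,
\]
as required. They also settle kind (a) with $n\ge2$, apart from $\beta_2$ when
$n=2$. In that case use
$|\sum_{m\bmod p^2}e((c_1m^3+c_2m)/p^2)|\le2p$ for $p\nmid c_1$. This gives
$|w_1|\le2$ and $B_{2,p}\le2p$.

In kind (b), $w$ is a constant multiple of $\leg kp$. Hence $w_1(x,k)$
vanishes unless $p\mid x$, so we may assume $\nu\ge1$. Each $w_i$ is a
multiple of a character of its second argument, and each later transform is a
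Gauss or Ramanujan sum. Therefore
\[
|w_1|\le p,\qquad|w_2|\le p^{3/2},\qquad
|w_3(z,\cdot)|\le p\gcd(y_0,p)^{1/2}\gcd(z,p)^{1/2},
\]
which suffices.

It remains to treat kind (a) with $n=1$. Below, $c_1,\ldots,c_4$ are nonzero
residues modulo $p$, and $c_5$ is an arbitrary residue. We have
$w=e(c_1m^3\bar k^2/p)$, so
\[
w_1(x,k)=\leg kp\frac1{\sqrt p}\sum_{s\bmod p}
e\Bigl(\frac{c_1ks^3+c_2xs}p\Bigr)\ll1
\]
by Weil's bound. If $p\mid x$, then $\sum_k\xi(k)w_1(x,k)\ll\sqrt p$ for
$\xi^2=1$, as one sees by summing over $k$ first. Thus $w_2(0,\cdot)\ll1$ when
$\nu\ge1$, and in that case the trivial bound $w_3\ll p$ is enough. If
$\nu=0$, the sum over $k$ is a Gauss sum, and Weil's bound gives
\[
w_2(y,x_1)=\frac{\epsilon_p}{\sqrt p}\sum_{s\bmod p}
\leg{c_1s^3+c_2yx_1^2}pe\Bigl(\frac{c_3s}p\Bigr)\ll1.
\]
For $\nu'\ge1$ the trivial bound $w_3\ll\sqrt p$ is now enough. For
$\nu=\nu'=0$,
\[
|w_3|=\frac1p\Bigl|\sum_{x_1\ne0}\sum_s\leg{c_1s^3+c_4x_1^2}p
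e\Bigl(\frac{c_3s+c_5x_1}p\Bigr)\Bigr|.
\]
Substitute $x_1=su$ when $s\ne0$. The sum over $s$ becomes a Gauss sum, and
\[
|w_3|=\frac1{\sqrt p}\Bigl|\sum_u\leg{c_3+c_5u}p
e\Bigl(-\frac{\bar c_1c_4u^2(c_3+c_5u)}p\Bigr)\Bigr|+O(1).
\]
The polynomial in the exponential has degree $2$ or $3$, so Weil's bound gives
$w_3\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
The three sums in \eqref{eq:Istar} have the same value of $Z$. In
\eqref{eq:reflection} we may restrict to $|\ell|\le ZX^\eps$ with a negligible
error. For each such $\ell$, there are $O(X^\eps)$ choices of pieces with
$k_0\ll X$, and the other choices contribute nothing. Use the same $\ell$ and
the same choices in all three sums, and apply Lemma~\ref{lem:jacobi}.

For fixed $Z$, the two main terms contribute multiples of
$t^6H\sqrt K=Z^{3/2}t^{13}$ and $t^6K\sqrt H=Z^{3/2}t^{14}$, with coefficients
independent of $t$. Both cancel in $I^*$.

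For the errors, let $\ell_2$ be the squarefull part of a positive integer
$\ell$. There are $O(Z^{1/2})$ squarefull and $O(Z^{1/3})$ cubefull integers
up to $Z$. Hence
\[
\sum_{\ell\le Z}\ell_2^{1/2}\ll Z^{1+\eps},\qquad
\sum_{\ell\le Z}\ \prod_{p\mid\ell,\ p^3\nmid\ell}p^{-1}\ll Z^{1/3+\eps}.
\]
The denominators of our rational numbers $\ell$ divide $D\ll q^{O(1)}$. By
Lemma~\ref{lem:sizes},
\[
I^*\ll Y^{O(1)}X^\eps\,\frac{t^6}Z\bigl(ZH+Z^{1/3}H\sqrt K+ZK+Z^3\bigr),
\]
where the exponent of $Y$ is absolute. Since $Z\ge t^6$, each term in
parentheses is at most $Z^3$. Finally $t^6Z^2=X^2t^{-18}$.
\end{proof}

\section{Proof of the estimate for the nonprincipal contribution}

From now on \eqref{eq:parameters} holds and $\Theta\ge99/100$. By
\eqref{eq:coeff} and the decay of $W$, pairs of height greater than $tX^\eps$
make a negligible contribution to \eqref{eq:I}. We consider only the other
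pairs. All pairs in the support of $\omega$ have $ab\Delta\ne0$.

\subsection{Mellin inversion}

Put $T=X^\eps$ and $g=\gcd(a^3,b^2)$. Let $\sigma(a,b)\le\Theta$ be the least
number in $[1/2,1]$ such that $L(s,E_{a,b})$ has no zeros with
$\Re s>\sigma(a,b)$ and $|\Im s|\le2T$. Let $\mathcal T_1(a,b)$ be the sum
in \eqref{eq:I} with $q$ replaced by $1$.

\begin{lemma}\label{lem:row}
Let $\sigma(a,b)\le\sigma\le1$. For the primes $q$ in \eqref{eq:I} and for
$q=1$,
\begin{equation}\label{eq:row}
\mathcal T_q(a,b)\ll X^{\sigma+\eps}g^{\max(0,2/3-\sigma)}.
\end{equation}
If $q\nmid\Delta$, then
\begin{equation}\label{eq:removeq}
\mathcal T_q(a,b)=\mathcal T_1(a,b)+O(X^{\Theta+\eps}Y^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
For $p\nmid6\Delta$, Lemma~\ref{lem:coeff} and Hasse's bound give
\[
D_p(s;a,b)L_p(s,E_{a,b})=1+O(p^{-2\Re s})\qquad(\Re s>1/2).
\]
For $1/2\le\sigma\le2/3$, interpolation in \eqref{eq:coeff} gives
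$\alpha_{a,b}(p^n)\ll n^2p^{n\sigma}g_p^{2/3-\sigma}$. It follows that
$\prod_{p\nmid Mq}D_p(s;a,b)=P(s)/L(s,E_{a,b})$, where $P$ is holomorphic in
$\Re s>1/2$ and
\[
P(s)\ll X^\eps g^{\max(0,2/3-\sigma)}\qquad(\Re s\ge\sigma+\eps).
\]

By modularity \cite{bcdt}, $L(s,E_{a,b})$ is entire and polynomially bounded
in vertical strips in terms of $|s|$ and $|\Delta|$. Littlewood's argument
then gives
\begin{equation}\label{eq:reciprocal}
L(s,E_{a,b})^{-1}\ll X^\eps\qquad(\Re s\ge\sigma+\eps,\ |\Im s|\le T).
\end{equation}
Indeed, the Borel--Carath\'eodory inequality on disks centered on $\Re s=2$
gives $\log L\ll\log X$ for $\Re s\ge\sigma+\eps/2$. The three circles theorem
improves this to $(\log X)^{1-\delta}$ for $\Re s\ge\sigma+\eps$, with
$\delta=\delta(\eps)>0$. Compare \cite[Section~4.2]{ji}.

Mellin inversion gives
\[
\mathcal T_q(a,b)=\frac1{2\pi i}\int_{(2)}
\widetilde W\Bigl(s,\frac a{t^4},\frac b{t^6}\Bigr)
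\frac{P(s)X^s}{L(s,E_{a,b})}\dd s.
\]
Truncate at height $T$ and move to $\Re s=\sigma+\eps$. The tails and the
horizontal segments are negligible by the decay of $\widetilde W$, and we
obtain \eqref{eq:row}. For \eqref{eq:removeq}, take $\sigma=\Theta$ and use
$D_q=1+O(q^{-1/2})$.
\end{proof}

\subsection{Zero density and curves of small height}

\begin{proof}[Proof of Proposition~\ref{prop:np}]
Write $(a,b)=(a_1u^4,b_1u^6)$ with $(a_1,b_1)$ minimal, and put
$Q_0=Y^{1/18}$.

First consider minimal pairs of height greater than $Q_0$. Divide them into
dyadic ranges of height $Q$, and divide the values of $\sigma(a,b)$ into
intervals $[\sigma,\sigma+\eps)$. The number of pairs $(a,b)$ in one class is
\begin{equation}\label{eq:count}
\ll X^\eps\frac tQ\bigl(Q^{20(1-\sigma)}+Q^{1-\eta}\bigr).
\end{equation}
This is trivial for $\sigma=1/2$, and follows from \eqref{eq:density}
otherwise.

Let $\sigma=1/2+y\le2/3$. Then \eqref{eq:count} is $O(X^\eps t^{10-20y})$. For
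a given $g$, the nonzero integer $a$ is a multiple of the radical
$\operatorname{rad}g$, and the nonzero integer $b$ is a multiple of a fixed
integer that is at least $g^{1/2}$. Summing over all our pairs,
\[
\sum_{a,b}g^{1/2}\ll X^\eps t^{10}\sum_{g\le X}\frac1{\operatorname{rad}g}
\ll X^\eps t^{10}.
\]
Apply \eqref{eq:row} and H\"older's inequality, with weight $1/3-2y$ on this
sum and weight $2/3+2y$ on the number of pairs. The class contributes
$O(X^\eps t^\gamma)$, where
\[
\gamma=10-20y\Bigl(\frac23+2y\Bigr)+\frac{94}5\Bigl(\frac12+y\Bigr)
=\frac{97}5+\frac{82}{15}y-40y^2<19.59.
\]
This is acceptable, since $tX^{99/100}\asymp t^{19.612}$.

For $2/3\le\sigma\le\Theta$, the class contributes
\[
\ll X^\eps\bigl(tQ^{19-20\sigma}X^\sigma+tQ_0^{-\eta}X^\Theta\bigr).
\]
The first term in parentheses is largest at an endpoint. At $\sigma=2/3$ it is
$O(X^\eps t^{19.2})$, and at $\sigma=\Theta$ it is $O(tQ_0^{-4/5}X^\Theta)$.
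Both are acceptable.

Now let $(a_1,b_1)$ have height at most $Q_0$. If $\omega_q(a,b)\ne0$, then
$q\nmid u$ and $q$ divides $a_1^3b_0^2-a_0^3b_1^2$. This integer is
$O(Q_0^{12})$, so it vanishes. Hence $(a_1,b_1)=(a_0d^2,b_0d^3)$, where
$d\in\Q^\times$ has bounded denominator and $d\ll Q_0^2$. There are
$O(X^\eps tQ_0)$ such pairs $(a,b)$. The number $d$ is not a square, since
the pair is nonprincipal. On the support of $\omega_3$ it is a square in
$\Q_3$, so $-d$ is not a square either.

Dirichlet $L$-functions have no zeros in $\Re s>7/8$ \cite{qrh}. The explicit
formula for the quadratic characters attached to $\pm d$ therefore gives
$\operatorname{avg}_q\leg dq\ll Y^{-1/9}$. For each pair, $O(1)$ of the primes
$q$ divide $u$. For the other primes, $\omega_q(a,b)=\leg dq$ and
$q\nmid\Delta$. By Lemma~\ref{lem:row} with $\sigma=\Theta$, these pairs
contribute
\[
\ll tQ_0X^{\Theta+\eps}Y^{-1/9}=tX^{\Theta+\eps}Y^{-1/18}.\qedhere
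\]
\end{proof}

\section{Derivation of the main term}

\subsection{The averaged Euler product and the real integral}

\begin{lemma}[Nonvanishing]\label{lem:nonzero}
The function $\mathcal Q$ is holomorphic, bounded and nonzero in
$\Re s>19/20$. For every $s_0$ with $19/20<\Re s_0<1$, the weight $V$ can be
chosen so that $\mathcal W(s_0)\ne0$.
\end{lemma}

\begin{proof}
For $\Re s>19/20$, Lemma~\ref{lem:coeff} gives
\begin{equation}\label{eq:Pj}
P_{p,0}=1+O(p^{-19/10}),\qquad P_{p,j}=1+O(p^{-11/20})\quad(j\ge1),
\end{equation}
with absolute constants. In the second estimate we used that
$\alpha_{a,b}(p)=0$ when $p$ divides $a$ and $b$. Each factor with $p\nmid M$
in \eqref{eq:Q} is thus $1+O(p^{-31/20})$. It is nonzero because $M$ contains
all small primes. This proves the first assertion.

Let $\Phi(z)=\int_0^\infty W_0(y)y^{s_0-2}e(z/y)\dd y$. The substitution
$y\mapsto1/y$ shows that $\Phi$ is a Schwartz function. If $V$ is supported
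near $(0,1)$, then
\[
\mathcal W(s_0)=\iint V(h,k)\int_0^\infty
\Phi\bigl(h^3/k^2+a_0u^4h+b_0u^6k\bigr)\dd u\dd h\dd k.
\]
The inner integral is continuous near $(h,k)=(0,1)$. We have
$\int_0^\infty e(b_0u^6/y)\dd u=Ay^{1/6}$ with $A\ne0$, and the partial
integrals are $O(y^{1/6})$. The value of the inner integral at $(0,1)$ is
therefore $A\int_0^\infty W_0(y)y^{s_0-11/6}\dd y$. It is nonzero by
\eqref{eq:stieltjes}, since $s_0-5/6\notin\Z$. Any nonzero $V\ge0$ supported
close enough to $(0,1)$ will do.
\end{proof}

\subsection{Averaging over nonminimal models}

The following average is modeled on \cite[Section~5.2]{ji}.

\begin{proof}[Proof of Proposition~\ref{prop:pr}]
For a principal pair, $\omega_q(a_0u^4,b_0u^6)=\one_{q\nmid u}$. By
Lemma~\ref{lem:row}, we may replace the average of $\omega_q\mathcal T_q$ by
$\mathcal T_1$, with a total error $O(tX^{\Theta+\eps}Y^{-1/2})$. By
\eqref{eq:scaling}, the Dirichlet series of $\mathcal T_1$ is $P_u(s)/L(s,E)$,
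where
\[
P_u=\prod_{p\mid M}L_p(s,E)\prod_{p\nmid M}P_{p,v_p(u)}
=P_1\sum_{d\mid u}r_s(d).
\]
Here $r_s$ is multiplicative and supported on integers coprime to $M$, with
$r_s(p^j)=(P_{p,j}-P_{p,j-1})/P_{p,0}$. By \eqref{eq:Pj}, both $P_1$ and
$\sum_d|r_s(d)|d^{-1/2}$ are bounded in $\Re s>19/20$.

The period of $\omega(a_0u^4,b_0u^6)$ divides a power of $M$. Hence, for $d$
coprime to $M$, bounded $\Re s$ and every $A$,
\[
\sum_{d\mid u}\omega(a_0u^4,b_0u^6)\,
\widetilde W\Bigl(s,\frac{a_0u^4}{t^4},\frac{b_0u^6}{t^6}\Bigr)
=\frac{\varpi t}d\,\mathcal W(s)
+O\Bigl(\frac{\min(1,t/d)}{(1+|s|)^A}\Bigr).
\]
Multiply by $P_1r_s(d)$ and sum over $d$, using $\min(1,t/d)\le(t/d)^{1/2}$.
The result is $t\mathcal W(s)\mathcal Q(s)+O(t^{1/2}(1+|s|)^{-A})$. On
$\Re s\ge\Theta+\eps$, the function $1/L(s,E)$ is holomorphic, and it is
polynomially bounded by the proof of \eqref{eq:reciprocal}. Integrating on
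$\Re s=\Theta+\eps$ gives $tS(X)+O(t^{1/2}X^{\Theta+\eps})$. As $Y\ll t$, this
proves the proposition.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eta\le1/2$. Suppose that $\Theta>99/100$. Take
$t=X^{5/94}$ and $Y=t^{1/(100C_0)}$. Proposition~\ref{prop:dual} gives
\[
I^*(X,t)\ll t^{19.61+\eps}\ll tX^{99/100}.
\]
Propositions~\ref{prop:np} and \ref{prop:pr} apply to all three sums in
\eqref{eq:Istar}. Define $\delta>0$ by $X^\delta=Y^{\eta/18}$, and put
$\Theta_1=\max(99/100,\Theta-\delta)<\Theta$. This number does not depend on
$E$ or $V$. For large $X$ we obtain
\[
\frac1{2\pi i}\int_{(2)}\mathcal F(s)X^s\dd s\ll X^{\Theta_1+\eps},
\]
where
\[
\mathcal F(s)=(1-2^{12s-12})(1-2^{12s-13})
\frac{\mathcal W(s)\mathcal Q(s)}{L(s,E)}.
\]
Moving the contour to the right shows that the integral is $O(X^A)$ as
$X\to0$, for every $A$. Its Mellin transform therefore continues $\mathcal F$
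holomorphically to $\Re s>\Theta_1$.

By the definition of $\Theta$, we can choose $E\in\mathcal E$ such that
$L(s,E)$ has a zero $s_0$ with $\Re s_0>\Theta_1$. There are no zeros on
$\Re s=1$ \cite{js}, so $\Re s_0<1$ and the first two factors of $\mathcal F$
are nonzero at $s_0$. By Lemma~\ref{lem:nonzero}, we can choose $V$ so that
$\mathcal W(s_0)\mathcal Q(s_0)\ne0$. Then $\mathcal F$ has a pole at $s_0$,
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
If the second alternative fails for some $\eta$, then
$N(\sigma,Q,T)\ll Q^{1-\eta}$ for all $\sigma>1/2$ and all $T$. Thus
\eqref{eq:density} holds, and Theorem~\ref{thm:main} gives the first
alternative.
\end{proof}

\section{AI statement}

The argument and the text were produced by Claude, an AI system made by
Anthropic. They have not been refereed or formally verified.

\end{document}
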